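\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\numberwithin{equation}{section}

\begin{document}

\title[Talagrand's surface area in the symmetric group]{Cosets minimize Talagrand's surface area\\ in the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $A\subset S_n$ and $\sigma\in A$, let $h_A(\sigma)$ count the transpositions that take $\sigma$ out of $A$. We show that
$$
\frac1{|A|}\sum_{\sigma\in A}\sqrt{h_A(\sigma)}\ \geq\ \sqrt{\binom n2-\binom k2}
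$$
whenever $0<|A|\leq k!$ and $n\geq k\geq k_0$, where $k_0$ is an absolute constant. The only extremal sets are the cosets of the pointwise stabilizers of $n-k$ points, and the statement is false for every exponent below $1/2$. This solves the isoperimetric problem for Talagrand's surface area in the transposition graph at all large factorial cardinalities. It strengthens a theorem of Ellis, Filmus and Friedgut, which treats the exponent $1$ when $n-k$ is fixed and $n$ is large. We deduce sharp inequalities of Margulis and Kahn--Park type for permutations.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_n$ be the group of permutations of $\{1,\dots,n\}$. We view it as the \emph{transposition graph}, in which $\sigma$ is adjacent to $\sigma\tau$ for every transposition $\tau$. This graph is regular of degree $N_n:=\binom n2$. Its natural analogues of subcubes are the \emph{$t$-cosets}
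$$
\{\sigma\in S_n:\ \sigma(i_1)=j_1,\dots,\sigma(i_t)=j_t\},
$$
where $i_1,\dots,i_t$ are distinct and so are $j_1,\dots,j_t$. Our purpose is to determine for which notions of surface area these sets are isoperimetric.

\subsection{Moments of the boundary}
Given a nonempty $A\subset S_n$ and $\sigma\in A$, let $h_A(\sigma)$ be the number of neighbours of $\sigma$ outside $A$. Write $\E_A$ for the average over $A$, $\nabla A$ for the set of edges leaving $A$, and $\partial A=\{\sigma\in A:h_A(\sigma)>0\}$. An $(n-k)$-coset has $k!$ elements, and on it $h_A$ is identically $N_n-N_k$. We ask for which $\beta>0$ one has
\begin{equation}\label{eq:question}
\E_A h_A^{\beta}\geq (N_n-N_k)^{\beta}\qquad\text{for all }A\subset S_n\text{ with }0<|A|\leq k!.
\end{equation}
By Jensen's inequality, \eqref{eq:question} gets stronger as $\beta$ decreases.

For $\beta=1$ we have $\E_Ah_A=|\nabla A|/|A|$. A conjecture of Ben Efraim (see \cite{EFF1,EFF2}) predicts that initial segments of the lexicographic order minimize $|\nabla A|$ among sets of a given size, and the segment of size $k!$ is an $(n-k)$-coset. For sizes divisible by $(n-1)!$ the conjecture follows from the spectral gap computed by Diaconis and Shahshahani \cite{DS}. Ellis, Filmus and Friedgut \cite{EFF2} proved it for the size $(n-t)!$ when $n$ is large in terms of $t$. Conjugation-invariant sets were studied in \cite{AEK}.

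For $\beta<1$ the problem has a long history on the hypercube. Talagrand \cite{Tal} introduced the surface area corresponding to $\beta=1/2$ and showed that subcubes minimize it up to a constant factor; see also Bobkov and G\"otze \cite{BG}. Kahn and Park \cite{KP} proved that subcubes of codimension one and two are exact minimizers for $\beta=\log_2(3/2)$. Beltran, Ivanisvili and Madrid \cite{BIM} extended this to every codimension. The exponent was then lowered by Durcik, Ivanisvili and Roos \cite{DIR}, and the value $1/2$ was reached by Durcik, Ivanisvili, Roos and Xie \cite{DIRX}. All these proofs rely on the product structure of the cube. On $S_n$, semigroup methods give isoperimetric estimates up to constant factors (see \cite{KKRT}). To our knowledge \eqref{eq:question} was not known for any $\beta<1$, even when $k=n-1$.

Our main result gives \eqref{eq:question} for all $\beta\geq1/2$, with no relation assumed between $n$ and $k$.

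\begin{theorem}\label{thm:main}
There is an absolute constant $k_0$ with the following property. If $n\geq k\geq k_0$ and $A\subset S_n$ satisfies $0<|A|\leq k!$, then
\begin{equation}\label{eq:main}
\E_A\sqrt{h_A}\ \geq\ \sqrt{N_n-N_k}.
\end{equation}
Equality occurs if and only if $A$ is an $(n-k)$-coset.
\end{theorem}

The exponent is critical: if $\beta<1/2$ and $n-k\geq1$ are fixed, then \eqref{eq:question} fails for all large $n$ (Section~\ref{sec:app}). Between consecutive factorials the theorem loses little. If $k_0\leq k<n$ and $(k-1)!\leq m\leq k!$, comparison with an $(n-k+1)$-coset shows that it determines $\min_{0<|A|\leq m}\E_A\sqrt{h_A}$ within the factor $(1+\frac1{n-k})^{1/2}$.

The Cauchy--Schwarz inequality gives $(\sum_{A}\sqrt{h_A})^2\leq|\nabla A||\partial A|$. We thus obtain a sharp form, for permutations, of the inequality of Margulis \cite{Mar} between the edge and vertex boundaries. Compare \cite[Corollary 1.2]{BIM}.

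\begin{corollary}\label{cor:margulis}
Under the assumptions of Theorem~\ref{thm:main},
$$
|\nabla A|\ \geq\ \frac{|A|}{|\partial A|}\,(N_n-N_k)\,|A|.
$$
\end{corollary}

Since $|\partial A|\leq|A|$, this contains the case $|A|=k!$, $k\geq k_0$, of Ben Efraim's conjecture.

\begin{remark}
We do not compute $k_0$, and we make no claim for $k<k_0$, which concerns sets of bounded size. Nor do we prove Ben Efraim's conjecture for other cardinalities. For general cardinalities its analogue is false for every $\beta<1$; see Section~\ref{sec:app}.
\end{remark}

\subsection{Separating the group}
For disjoint $A,B\subset S_n$ let $\nabla(A,B)$ be the set of edges between them. Kahn and Park \cite{KP} asked how many edges of a cut in the hypercube can be saved by deleting a set $W$ of vertices. In $S_n$ the trivial bound is $N_n\approx n^2/2$ edges per deleted vertex. For sets of the size of a $t$-coset with $t$ fixed, the correct power of $n$ is $3/2$.

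\begin{corollary}\label{cor:sep}
Let $1\leq t\leq n-k_0$, and let $(A,B,W)$ be a partition of $S_n$ with $|A\cup W|\leq(n-t)!$. Then
$$
|\nabla(A,B)|+\sqrt{2t}\,n^{3/2}|W|\ \geq\ (N_n-N_{n-t})\,|A\cup W|.
$$
\end{corollary}

There is equality when $A$ is a $t$-coset and $W=\emptyset$. Section~\ref{sec:app} shows that $3/2$ cannot be replaced by a smaller number.

\subsection{The method}
As in \cite{Tal,BG,KP}, we argue by induction with a Bellman function of the size of $A$, and split $A$ according to the value of $\sigma(i)$. Two new difficulties appear on $S_n$.

First, the split gains too little when the pieces have nearly equal sizes. If this happens for every $i$, we average over $i$ instead, a device familiar from the work of Lee and Yau \cite{LY}.

Second, one piece may be large while the others are small and numerous. We then treat the small pieces as a single set. This requires subtracting $1$ under the square root, which is too costly where $h_A$ is small. We therefore prove a stronger statement, in which $(\E\sqrt h)^2$ is replaced by a smaller mean $M(h)$. This mean still obeys Minkowski's inequality, and it is stable under subtraction.

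\section{The proofs}

Logarithms are natural, $x_+=\max\{x,0\}$, and $C,c$ denote positive absolute constants that may change from line to line.

\subsection{An auxiliary mean}
For $x,v\geq0$ put $\omega(x,v)=\min\{\sqrt{vx},\,2x\}$. For a function $g\geq0$ on a finite probability space define
$$
Q(g)=\inf_{v>0}\frac{\E\,\omega(g,v)+v}{2v^{3/4}},\qquad M(g)=Q(g)^4 .
$$
Thus, for $u\geq0$, we have $M(g)\geq u$ if and only if
\begin{equation}\label{eq:dual}
\E\,\omega(g,v)\geq 2u^{1/4}v^{3/4}-v\qquad\text{for all }v\geq0.
\end{equation}
Clearly $M$ is monotone, and $M(sg)=sM(g)$ for $s\geq0$.

\begin{lemma}\label{lem:mean}
The following hold.
\begin{enumerate}[(a)]
\item $M(g)\leq(\E\sqrt g)^2$, and $M(1_F)=\PP(F)^2$ for every event $F$.
\item If the space is partitioned into sets $F_j$, each with its conditional measure, then $Q(g)\geq\sum_j\PP(F_j)\,Q(g|_{F_j})$.
\item $M(g_1+g_2)\geq M(g_1)+M(g_2)$.
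\item If $0\leq d\leq g$, then $M(g-d)\geq M(g)-4\E d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim follows from $\omega(g,v)\leq\sqrt{vg}$ on optimizing in $v$. For the second, let $p=\PP(F)$. We need $p\min\{\sqrt v,2\}\geq2\sqrt p\,v^{3/4}-v$. The right-hand side is at most $p\sqrt v$ by the AM--GM inequality, and its maximum over $v$ is $27p^2/16\leq2p$.

(b) $Q(g)$ is an infimum of affine functions of the law of $g$.

(c) The function $\omega$ is concave and homogeneous of degree one, hence superadditive. We may assume $u:=M(g_1)+M(g_2)>0$. With $v_i=vM(g_i)/u$, \eqref{eq:dual} gives
$$
\E\,\omega(g_1+g_2,v)\geq\sum_{i=1}^2\E\,\omega(g_i,v_i)\geq\sum_{i=1}^2\frac{M(g_i)}u\,(2u^{1/4}v^{3/4}-v)=2u^{1/4}v^{3/4}-v.
$$

(d) Let $u=M(g)$ and $\delta=\E d$. We may assume $u>4\delta$. The map $\omega(\cdot,v)$ is $2$-Lipschitz, and $u^{1/4}-(u-4\delta)^{1/4}\geq\delta u^{-3/4}$. So for $v\geq u$,
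$$
\E\,\omega(g-d,v)\geq2u^{1/4}v^{3/4}-v-2\delta\geq2(u-4\delta)^{1/4}v^{3/4}-v.
$$
For $v<u$ we use $\omega(x,v)\geq\sqrt{v/u}\;\omega(x,u)$ and the first inequality above at $v=u$:
\[
\E\,\omega(g-d,v)\geq\sqrt{v/u}\,(u-2\delta)\geq\sqrt{v(u-4\delta)}\geq2(u-4\delta)^{1/4}v^{3/4}-v.\qedhere
\]
\end{proof}

\subsection{Three inductive inequalities}
For nonempty $A\subset S_n$ we write $Q(A)$ and $M(A)$ for $Q(h_A)$ and $M(h_A)$, computed with the uniform measure on $A$. Let
$$
m=|A|,\qquad A_{ij}=\{\sigma\in A:\sigma(i)=j\},\qquad a_{ij}=|A_{ij}|.
$$
The set $\{\sigma\in S_n:\sigma(i)=j\}$ induces a copy of the transposition graph on $S_{n-1}$, and every permutation outside this set has exactly one neighbour in it. We always regard $A_{ij}$ as a subset of $S_{n-1}$ when we write $h_{A_{ij}}$, $Q(A_{ij})$ or $M(A_{ij})$. Terms with weight $a_{ij}=0$ are omitted from weighted sums. A position $i$ is \emph{frozen} if $a_{ij}=m$ for some $j$. When $a_{ij}>0$ put
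$$
\Gamma_{ij}=\sum_{l=1}^n\Big(1-\frac{a_{il}}{a_{ij}}\Big)_+^2 .
$$

\begin{lemma}\label{lem:three}
Let $n\geq3$. For every $i$,
\begin{equation}\label{eq:row}
Q(A)\geq\sum_j\frac{a_{ij}}m\big(M(A_{ij})+\Gamma_{ij}\big)^{1/4}.
\end{equation}
Moreover,
\begin{equation}\label{eq:avg}
\Big(1-\frac2n\Big)^{1/4}Q(A)\geq\frac1n\sum_{i,j}\frac{a_{ij}}m\,Q(A_{ij}).
\end{equation}
Finally, if $\varepsilon=a_{ij}/m\in(0,1)$ and $A'=A\setminus A_{ij}\subset S_n$, then
\begin{equation}\label{eq:split}
Q(A)\geq\varepsilon\Big(M(A_{ij})+n-1-\frac{2(1-\varepsilon)}\varepsilon\Big)_+^{1/4}+(1-\varepsilon)\big(M(A')-4\big)_+^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $s_i(\sigma)$ count the transpositions $\tau$ that move $i$ and satisfy $\sigma\tau\notin A$. On $A_{ij}$ we have $h_A=h_{A_{ij}}+s_i$ and $s_i=\sum_{l\neq j}1_{F_l}$. Here $F_l$ consists of those $\sigma\in A_{ij}$ whose neighbour with value $l$ at $i$ is not in $A$. Distinct $\sigma$ have distinct such neighbours, so $|F_l|\geq(a_{ij}-a_{il})_+$. By Lemma~\ref{lem:mean}(a) and (c),
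\begin{equation}\label{eq:cell}
M(h_A|_{A_{ij}})\geq M(A_{ij})+\Gamma_{ij}.
\end{equation}
Now \eqref{eq:row} follows from Lemma~\ref{lem:mean}(b).

A transposition moves two positions, so $\frac1n\sum_i(h_A-s_i)=(1-\frac2n)h_A$. By concavity of $\omega(\cdot,v)$,
$$
\E_A\,\omega\big((1-\tfrac2n)h_A,v\big)\geq\frac1n\sum_{i,j}\frac{a_{ij}}m\,\E_{A_{ij}}\,\omega(h_{A_{ij}},v)
$$
for every $v$. This gives \eqref{eq:avg}.

Since $(1-x)_+^2\geq1-2x$, we have $\Gamma_{ij}\geq n-1-2(1-\varepsilon)/\varepsilon$. On $A'$ the difference $h_{A'}-h_A$ is $0$ or $1$, so $M(h_A|_{A'})\geq M(A')-4$ by Lemma~\ref{lem:mean}(d). Together with \eqref{eq:cell} and Lemma~\ref{lem:mean}(b), this proves \eqref{eq:split}.
\end{proof}

Very small sets will be handled by a rough estimate.

\begin{lemma}\label{lem:rough}
If $k\geq2$ and $A\subset S_n$ satisfies $0<|A|\leq k!$, then $M(A)\geq N_n-16k^2$.
\end{lemma}

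\begin{proof}
Let $d(A)=N_n-\E_Ah_A$ be the average degree of the graph induced on $A$. By Lemma~\ref{lem:mean}(d) it is enough to show $d(A)\leq4k^2$. Put $R=2k$ and $f(m)=2R\log m/\log R$. We show by induction on $m=|A|\leq R^k$, for all $n$ at once, that $d(A)\leq f(m)$. This suffices, because $k!\leq R^k$ and $f(m)\leq R^2$ in this range.

The case $m=1$ is trivial. Let $m\geq2$. After deleting the frozen positions we may assume that there are none. Suppose that $\varepsilon=a_{ij}/m\geq1/R$ for some $i,j$. At most $m-a_{ij}$ edges join $A_{ij}$ to the rest of $A$, so
$$
d(A)\leq\varepsilon f(\varepsilon m)+(1-\varepsilon)f((1-\varepsilon)m)+2(1-\varepsilon)=f(m)-\frac{2R}{\log R}\,\eta(\varepsilon)+2(1-\varepsilon),
$$
where $\eta(\varepsilon)=-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon)$. The inequality $\eta(\varepsilon)\geq(1-\varepsilon)\frac{\log R}R$ holds at $\varepsilon=1/R$ and at $\varepsilon=1$, hence between them by concavity. So $d(A)\leq f(m)$.

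Otherwise $a_{ij}<m/R$ for all $i,j$, and therefore $n>R$. Each edge inside $A$ lies in exactly $n-2$ of the sets $A_{ij}$. Hence $d(A)\leq\frac n{n-2}(f(m)-2R)$, which is at most $f(m)$ because $f(m)\leq Rn$.
\end{proof}

\subsection{The Bellman function}
Fix $\kappa>0$ so small that, with $\gamma=\kappa^{3/2}$,
\begin{equation}\label{eq:kappa}
(1+\gamma)\kappa^{-\gamma}\leq1+\frac\kappa4,\qquad160\kappa^2<1-2^{-\gamma},\qquad3\sqrt\kappa<4^{-9}.
\end{equation}
The integer $k_0$ will be chosen last, and \emph{no constant or threshold below depends on it}. For $r\geq1$ put
$$
\lambda_r=\min\{1,(r/k_0)^\gamma\},\qquad b_r=(r-1)\lambda_r .
$$
The factor $\lambda_r$ serves to make the base of the induction trivial. Note that
\begin{equation}\label{eq:lambda}
(r/s)^\gamma\lambda_s\leq\lambda_r\leq\lambda_s\qquad\text{for }r\leq s.
\end{equation}
Let $\Psi(x)=(2x-x^2)^4$ on $[0,1]$, extended by $0$ to the left and by $1$ to the right. This function is $C^1$, with a bounded piecewise continuous second derivative. For real $m>0$ define
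$$
w_r(m)=\Psi\Big(\frac{\log(r!/m)}{\log r}\Big)\quad(r\geq2),\qquad u_n(m)=\sum_{r=2}^nb_rw_r(m).
$$
Thus $w_r$ decreases from $1$ to $0$ on $[(r-1)!,r!]$ and is constant on either side of this interval. In particular $u_n$ is non-increasing, and
\begin{gather}
u_{n-1}(m)\leq u_n(m)\leq u_{n-1}(m)+n-1,\label{eq:step}\\
u_n(k!)=N_n-N_k\qquad\text{for }k_0\leq k\leq n.\label{eq:value}
\end{gather}

\begin{lemma}\label{lem:growth}
Let $3\leq k\leq n$ and $(k-1)!<m\leq k!$.
\begin{enumerate}[(a)]
\item If $1\leq s\leq k-1$, then $u_n(m/s)-u_n(m)\geq b_{k-1}\big(\frac{\log s}{2\log k}\big)^8$.
\item If $k>\kappa n$ and $n$ is large, then $u_{n-1}(m/n)\geq\big(1-\frac{2-\kappa}n\big)u_n(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On a subinterval of $[0,1]$ of length $\delta$, the function $2x-x^2$ increases by at least $\delta^2$. So $\Psi$ increases there by at least $\delta^8$. The interval $[m/s,m]$ lies in $[(k-2)!,k!]$. On the logarithmic scale, at least half of it lies in $[(r-1)!,r!]$ for $r=k-1$ or for $r=k$. The term with this index gives the claim.

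(b) For $3\leq r\leq n$ we have $w_{r-1}(m/n)\geq w_r(m)$, since $n(r-1)!\geq r!$ and $\log(r-1)\leq\log r$. By \eqref{eq:lambda}, $\lambda_{r-1}\geq(1-\frac\gamma{r-1})\lambda_r$, so $b_r-b_{r-1}\leq(1+\gamma)\lambda_n$. As $w_r(m)=0$ for $r<k$,
$$
u_n(m)-u_{n-1}(m/n)\leq(1+\gamma)\lambda_n\sum_{r=k}^nw_r(m).
$$
The sequence $w_r(m)$ is non-decreasing in $r$. So \eqref{eq:lambda} and Chebyshev's sum inequality give
$$
u_n(m)\geq\kappa^\gamma\lambda_n\,\frac{n+k-2}2\sum_{r=k}^nw_r(m).
$$
It remains to use \eqref{eq:kappa} and to note that $\frac{2(1+\kappa/4)}{(1+\kappa)n-2}\leq\frac{2-\kappa}n$ for large $n$.
\end{proof}

The next lemma takes the place of the two-point inequalities used on the hypercube. It compares the loss in Jensen's inequality with the gain from the terms $\Gamma_{ij}$.

\begin{lemma}\label{lem:npoint}
There is an absolute constant $c_0>0$ with the following property. Let $n\geq10$, and let $a_1,\dots,a_n\in[0,(n-1)!]$ have sum $m>0$. Put $\rho_j=na_j/m$, put $\Gamma_j=\sum_l(1-a_l/a_j)_+^2$ when $a_j>0$, and let
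$$
\Lambda=\frac{c_0\log n}{\lambda_n^{1/4}\,(1+\log\max_j\rho_j)} .
$$
Then there is $\Delta\geq0$ such that
\begin{align}
\sum_j\frac{a_j}m\,u_{n-1}(a_j)^{1/4}&\geq u_{n-1}(m/n)^{1/4}-\Delta,\label{eq:loss}\\
\sum_j\frac{a_j}m\big(u_{n-1}(a_j)+\Gamma_j\big)^{1/4}&\geq u_{n-1}(m/n)^{1/4}+(\Lambda-1)\Delta.\label{eq:gain}
\end{align}
\end{lemma}

\begin{proof}
Write $u=u_n(m)$ and $\lambda=\lambda_n$.

\medskip
\noindent\underline{Step 1}. We estimate derivatives. Let $\varphi(x)=u_{n-1}(e^x)$ and $y=\varphi^{1/4}$ for $e^x\leq(n-1)!$. Both functions are $C^1$ and piecewise $C^2$. Between consecutive factorials only one $w_r$ varies, and $b_r/\log r\leq\lambda n/\log n$ for $2\leq r\leq n$. Hence
\begin{equation}\label{eq:deriv}
|\varphi'|+|\varphi''|\leq C\lambda n/\log n,
\end{equation}
and the same bound holds for $x\mapsto u_n(e^x)$. We claim that
$$
|y'|+|y''|\leq\frac{C\lambda^{1/4}n}{(\varphi+n)^{3/4}\log n}.
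$$
If $e^x\geq(n-2)!$, then $\varphi\leq n$ and $y=b_{n-1}^{1/4}(2\xi-\xi^2)$, where $\xi\in[0,1]$ is affine in $x$ with slope $-1/\log(n-1)$. The claim is then clear. If $e^x\leq(n-2)!$, then $\varphi\geq b_{n-1}\geq\lambda n/2$. Thus $|\varphi'|\leq C\varphi$ and $\varphi\geq\lambda(\varphi+n)/3$, and the claim follows from \eqref{eq:deriv} and the chain rule.

If also $e^x\leq m$, then \eqref{eq:step} gives $\varphi+n\geq\max\{u,n\}$. So, with an absolute constant $C_1$,
$$
|y'|+|y''|\leq K:=\frac{C_1\lambda^{1/4}n}{(u+n)^{3/4}\log n}\qquad\text{for }e^x\leq\min\{m,(n-1)!\}.
$$

\medskip
\noindent\underline{Step 2}. We prove \eqref{eq:loss}. Let $B(\rho)=\rho\,y(\log(\rho m/n))$ and $B(0)=0$. On $(0,\max_j\rho_j]$ we have $B''=(y'+y'')/\rho\geq-K/\rho$. Hence $B(\rho)+K\rho\log\rho$ is convex on $[0,\max_j\rho_j]$. The $\rho_j$ have mean $1$, so Jensen's inequality gives \eqref{eq:loss} with
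$$
\Delta=\frac Kn\sum_{j=1}^n(\rho_j\log\rho_j-\rho_j+1)\geq0.
$$
We have $\rho\log\rho-\rho+1\leq9(1+(\log\rho)_+)(\sqrt\rho-1)^2$. Indeed, bound the left-hand side by $(\rho-1)^2$ if $\rho\leq4$, and by $\rho\log\rho$ otherwise. Consequently
\begin{equation}\label{eq:Delta}
\Delta\leq9K(1+\log\max_j\rho_j)\,H,\qquad\text{where}\quad H=\frac1n\sum_{j=1}^n(\sqrt{\rho_j}-1)^2 .
\end{equation}

\medskip
\noindent\underline{Step 3}. We prove \eqref{eq:gain}. Let $z=\frac1n\sum_j\sqrt{\rho_j}\leq1$. Then
$$
\sum_{j<l}(\sqrt{\rho_j}-\sqrt{\rho_l})^2=n^2(1-z^2)\geq n^2(1-z)=\frac{n^2H}2 .
$$
At most $9nH/4$ indices have $\rho_j<1/9$, so pairs of two such indices contribute at most $n^2H/8$. When $\rho_j>\rho_l$ we have $(\rho_j-\rho_l)^2/\rho_j\geq(\sqrt{\rho_j}-\sqrt{\rho_l})^2$. Therefore
$$
\sum_{j:\,\rho_j\geq1/9}\frac{a_j}m\,\Gamma_j=\frac1n\sum_{j:\,\rho_j\geq1/9}\ \sum_l\frac{(\rho_j-\rho_l)_+^2}{\rho_j}\geq\frac{3nH}8 .
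$$
For these $j$, the bound \eqref{eq:deriv} for $u_n$ gives $u_{n-1}(a_j)\leq u_n(m/(9n))\leq u+Cn$. Also $\Gamma_j\leq n$. By the mean value theorem, the left-hand side of \eqref{eq:gain} exceeds that of \eqref{eq:loss} by at least $c\,nH(u+n)^{-3/4}$. By \eqref{eq:Delta}, this is at least $\Lambda\Delta$ if $c_0$ is small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}: the induction}
We fix the remaining constants in the following order. First choose $\lambda_*\in(0,1/2]$ with
\begin{equation}\label{eq:star}
\frac{c_0}{2(2\lambda_*)^{1/4}}\geq1+\frac8\kappa .
\end{equation}
Next take $n_0$ large in terms of $\kappa$ and $\lambda_*$. Finally choose $k_0>n_0$ with
\begin{equation}\label{eq:k0}
N_{n_0}(n_0/k_0)^\gamma<(n_0!)^{-2}.
\end{equation}

\begin{proposition}\label{prop:main}
Every nonempty $A\subset S_n$ satisfies $M(A)\geq u_n(|A|)$. The inequality is strict if $A\neq S_n$ and no position is frozen.
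\end{proposition}

\begin{proof}
We use induction on $n$ and, for fixed $n$, on $m=|A|$. Put $u=u_n(m)$. If $A=S_n$, then $u=0$. If $A=A_{ij}$ for some $i,j$, then $h_A=h_{A_{ij}}+n-1$, and the claim follows from Lemma~\ref{lem:mean}(c) and \eqref{eq:step}. So assume that $A\neq S_n$ and that no position is frozen. Then $m\geq2$ and $u>0$, and we must show $M(A)>u$.

The graph is connected, so $\partial A\neq\emptyset$ and $M(A)\geq M(1_{\partial A})\geq(n!)^{-2}$. By \eqref{eq:k0} this settles $n\leq n_0$. Let $n>n_0$, define $k$ by $(k-1)!<m\leq k!$, and put $n'=\min\{n,k_0\}$. We distinguish four cases. In each we assume that the earlier ones do not apply.

\medskip
\noindent\underline{Case 1}: $k\leq\kappa n'$. For $r\leq n'/2$ we have $\lambda_r\leq2^{-\gamma}$. Since $n'>n_0$ is large, \eqref{eq:kappa} and Lemma~\ref{lem:rough} give
$$
u\leq\sum_{r=2}^nb_r\leq N_n-(1-2^{-\gamma})\frac{(n')^2}{10}<N_n-16k^2\leq M(A).
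$$

From now on $k>\kappa n'>\kappa n_0$, so $k$ is large.

\medskip
\noindent\underline{Case 2}: $\lambda_k\geq\lambda_*$, and $\varepsilon:=a_{ij}/m\geq(\log k)^9/k$ for some $i,j$. Put
$$
G=b_{k-1}\Big(\frac{\log2}{2\log k}\Big)^8 .
$$
Then $G\geq\varepsilon G\geq c\lambda_*\log k>32$. By Lemma~\ref{lem:growth}(a), $u_n(m/2)\geq u+G$. Also $m\leq(n-1)!/\varepsilon\leq n!/2$, so
$$
u\geq b_nw_n(n!/2)\geq b_n\Big(\frac{\log2}{\log n}\Big)^8\geq G,
$$
because $(x-1)/(\log x)^8$ increases for large $x$. For $0\leq x\leq u/2$ we have
\begin{equation}\label{eq:root}
(u+x)^{1/4}\geq u^{1/4}+\frac x{8u^{3/4}},\qquad(u-x)^{1/4}\geq u^{1/4}-\frac x{2u^{3/4}}.
\end{equation}
By \eqref{eq:split}, \eqref{eq:step} and the induction hypothesis, $Q(A)\geq\varepsilon(U_1)_+^{1/4}+(1-\varepsilon)(U_2)_+^{1/4}$, where
$$
U_1=u_n(\varepsilon m)-\frac{2(1-\varepsilon)}\varepsilon,\qquad U_2=u_n((1-\varepsilon)m)-4 .
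$$
If $\varepsilon\leq1/2$, then $U_1\geq u+G/2$ and $U_2\geq u-4$. So \eqref{eq:root} gives
$$
u^{3/4}\big(Q(A)-u^{1/4}\big)\geq\frac{\varepsilon G}{16}-2>0.
$$
If $\varepsilon>1/2$, then $U_1\geq u-4(1-\varepsilon)$ and $U_2\geq u+G/2$. The same quantity is then at least $(1-\varepsilon)(G/16-2)>0$.

\medskip
\noindent\underline{Case 3}: $k\leq\kappa n$. As Case 1 does not apply, $k>\kappa k_0$, and so $\lambda_k\geq\kappa^\gamma\geq1/2\geq\lambda_*$. As Case 2 does not apply, all $a_{ij}$ are at most $m/\sqrt k$. Since $b_{k-1}\geq k/4$, Lemma~\ref{lem:growth}(a) gives $u_n(a_{ij})\geq u+4^{-9}k$ whenever $a_{ij}>0$.

For $r\leq k_0$ we have $1-\lambda_r\leq\gamma\log(k_0/r)\leq\gamma k_0/r$. Hence
$$
N_n-u\leq\sum_{r=2}^k(r-1)+\sum_{r=2}^{k_0}(r-1)(1-\lambda_r)\leq\frac{k^2}2+\gamma k_0^2 .
$$
Since $k_0<k/\kappa\leq n$, this gives $2(N_n-u)/n\leq\kappa k+2\sqrt\kappa\,k<4^{-9}k$. By \eqref{eq:step},
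$$
u_{n-1}(a_{ij})-\Big(1-\frac2n\Big)u\geq4^{-9}k-\frac{2(N_n-u)}n>0 .
$$
Now \eqref{eq:avg} and the induction hypothesis yield $M(A)>u$.

\medskip
\noindent\underline{Case 4}: $k>\kappa n$. For each $i$ apply Lemma~\ref{lem:npoint} to $a_{i1},\dots,a_{in}$, obtaining $\Lambda_i$ and $\Delta_i$. We claim that $\Lambda_i\geq1+8/\kappa$.

If $\lambda_k<\lambda_*$, then $\lambda_n\leq\kappa^{-\gamma}\lambda_k\leq2\lambda_*$. Since $\rho_j\leq n$, the claim follows from \eqref{eq:star}. If $\lambda_k\geq\lambda_*$, then $\rho_j\leq(\log n)^9/\kappa$ for all $j$, because Case 2 does not apply. The claim then holds since $n$ is large.

Put $Y=u^{1/4}$. By Lemma~\ref{lem:growth}(b),
$$
u_{n-1}(m/n)^{1/4}\geq\Big(1-\frac2n\Big)^{1/4}Y+\frac{\kappa Y}{4n}.
$$
If $\Delta_i<\kappa Y/(4n)$ for every $i$, then \eqref{eq:avg}, \eqref{eq:loss} and the induction hypothesis give $Q(A)>Y$. Otherwise $\Delta_i\geq\kappa Y/(4n)$ for some $i$. For this $i$, \eqref{eq:row}, \eqref{eq:gain} and the induction hypothesis give
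\[
Q(A)>\Big(1-\frac2n\Big)Y+\frac8\kappa\cdot\frac{\kappa Y}{4n}=Y.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:mean}(a), Proposition~\ref{prop:main} and \eqref{eq:value},
$$
\big(\E_A\sqrt{h_A}\big)^2\geq M(A)\geq u_n(|A|)\geq u_n(k!)=N_n-N_k .
$$
If $A$ is an $(n-r)$-coset, then $h_A=N_n-N_r$, so equality holds exactly when $r=k$. If $A$ is not a coset, deleting its frozen positions turns it into a proper subset $A^0$ of some $S_r$ with no frozen position. Then $h_A=h_{A^0}+N_n-N_r$. By Lemma~\ref{lem:mean}(c), the strict part of Proposition~\ref{prop:main} and \eqref{eq:step},
$$
M(A)\geq M(A^0)+N_n-N_r>u_r(|A|)+N_n-N_r\geq u_n(|A|).
$$
So \eqref{eq:main} is strict.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:sep}}
We adapt the deduction made for the hypercube in \cite{KP}. Let $F=A\cup W$, which we may assume nonempty, and let $u=N_n-N_{n-t}\leq tn$. On $A$ we use $2\sqrt{uh_F}\leq h_F+u$, and on $W$ we use $h_F\leq n^2/2$. Since $\sum_{\sigma\in A}h_F(\sigma)=|\nabla(A,B)|$, Theorem~\ref{thm:main} gives
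$$
2u|F|\leq\sum_{\sigma\in F}2\sqrt{uh_F(\sigma)}\leq|\nabla(A,B)|+u|A|+\sqrt{2t}\,n^{3/2}|W|.
$$
The corollary follows because $|A|\leq|F|$.

\section{Appendix}\label{sec:app}

We give the two examples mentioned in the introduction.

The first plays the role that Hamming balls play in the cube. Fix $t\geq1$, let $n$ be large, and put $a=\lfloor n/2\rfloor$ and $X(\sigma)=|\{i\leq a:\sigma(i)\leq a\}|$. For uniform $\sigma$ the variable $X$ is hypergeometric, and $p_j=\PP(X=j)$ satisfies
$$
\frac{p_{j+1}}{p_j}=\frac{(a-j)^2}{(j+1)(n-2a+j+1)} .
$$
Choose an integer $x$ and a set $F$ of size $(n-t)!$ with $\{X>x\}\subset F\subset\{X\geq x\}$. Since $\PP(X\geq x)\geq n^{-t}$, Hoeffding's bound $\PP(X\geq\E X+s)\leq e^{-2s^2/a}$ \cite{Hoe} gives $x\leq n/4+\sqrt{tn\log n}$.

Let $\ell=\lfloor\sqrt{n/\log n}\rfloor$. For $x\leq j\leq x+\ell$ the ratio above is at least $1-C_t/\ell$, where $C_t$ denotes constants depending only on $t$. It follows that $p_x+p_{x+1}\leq C_t\,\PP(X>x)/\ell$. A transposition changes $X$ by at most $1$, so $\partial F\subset\{x\leq X\leq x+1\}$. Therefore
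$$
|\partial F|\leq C_t\sqrt{\frac{\log n}n}\,|F|,\qquad\E_Fh_F^\beta\leq C_t\,n^{2\beta-1/2}\sqrt{\log n}.
$$
For $\beta<1/2$ the last expression is $o(n^\beta)$, so \eqref{eq:question} fails for $k=n-t$. Moreover, the partition $A=F\setminus\partial F$, $W=\partial F$, $B=S_n\setminus F$ has $\nabla(A,B)=\emptyset$. So the coefficient of $|W|$ in Corollary~\ref{cor:sep} must be at least $n^{3/2}/(C_t\sqrt{\log n})$.

The second example shows that for $\beta<1$ lexicographic segments are not optimal at all cardinalities. Fix $q\in(0,1)$ so small that $2q^{1-\beta}<1+q$. Let $s=\lfloor(1-q)n\rfloor$ and $A=\{\sigma:\min\{\sigma(1),\sigma(2)\}\leq s\}$. If both $\sigma(1)$ and $\sigma(2)$ are at most $s$, then $h_A(\sigma)=0$. Otherwise $h_A(\sigma)=n-s-1$. Thus $A$ has density $1-q^2+o(1)$, and
$$
\E_Ah_A^\beta=\Big(\frac{2q}{1+q}+o(1)\Big)(qn)^\beta .
$$
On the lexicographic segment $L$ of the same size, $\sigma(1)$ omits $(q^2+o(1))n$ values, so $h_L\geq(q^2-o(1))n$. By the choice of $q$, we get $\E_Ah_A^\beta<\E_Lh_L^\beta$ for large $n$.

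\begin{thebibliography}{99}

\bibitem{AEK} N. Atzmon, D. Ellis and D. Kogan, \emph{An isoperimetric inequality for conjugation-invariant sets in the symmetric group}, arXiv:1409.4542.

\bibitem{BIM} D. Beltran, P. Ivanisvili and J. Madrid, \emph{On sharp isoperimetric inequalities on the hypercube}, arXiv:2303.06738.

\bibitem{BG} S. G. Bobkov and F. G\"otze, \emph{Discrete isoperimetric and Poincar\'e-type inequalities}, Probab. Theory Related Fields 114 (1999), 245--277.

\bibitem{DS} P. Diaconis and M. Shahshahani, \emph{Generating a random permutation with random transpositions}, Z. Wahrsch. Verw. Gebiete 57 (1981), 159--179.

\bibitem{DIR} P. Durcik, P. Ivanisvili and J. Roos, \emph{Sharp isoperimetric inequalities on the Hamming cube near the critical exponent}, arXiv:2407.12674.

\bibitem{DIRX} P. Durcik, P. Ivanisvili, J. Roos and X. Xie, \emph{Sharp isoperimetric inequalities on the Hamming cube II: The critical exponent}, arXiv:2602.20462.

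\bibitem{EFF1} D. Ellis, Y. Filmus and E. Friedgut, \emph{A quasi-stability result for dictatorships in $S_n$}, arXiv:1209.5557.

\bibitem{EFF2} D. Ellis, Y. Filmus and E. Friedgut, \emph{Low-degree Boolean functions on $S_n$, with an application to isoperimetry}, arXiv:1511.08694.

\bibitem{Hoe} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem{KP} J. Kahn and J. Park, \emph{An isoperimetric inequality for the Hamming cube and some consequences}, Proc. Amer. Math. Soc. 148 (2020), 4213--4224.

\bibitem{KKRT} B. Klartag, G. Kozma, P. Ralli and P. Tetali, \emph{Discrete curvature and abelian groups}, Canad. J. Math. 68 (2016), 655--674.

\bibitem{LY} T.-Y. Lee and H.-T. Yau, \emph{Logarithmic Sobolev inequality for some models of random walks}, Ann. Probab. 26 (1998), 1855--1873.

\bibitem{Mar} G. A. Margulis, \emph{Probabilistic characteristics of graphs with large connectivity}, Problemy Peredachi Informatsii 10 (1974), 101--108.

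\bibitem{Tal} M. Talagrand, \emph{Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem}, Geom. Funct. Anal. 3 (1993), 295--314.

\end{thebibliography}

\end{document}
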